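\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\comm}{Comm}
\DeclareMathOperator{\nd}{Nbhd}
\newcommand{\G}{\mathbf{G}}
\newcommand{\ar}{\mathbf{G}(\mathcal{O}_S)}
\newcommand{\QI}{\mathcal{QI}}
\newcommand{\ap}{\mathcal{A}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\bg}{\overline{\Gamma}}
\newcommand{\se}{\subseteq}
\newcommand{\e}{\varepsilon}
\newcommand{\sect}[1]{\par\bigskip\noindent{\Large\textbf{#1}}\par\nopagebreak\bigskip}
\newcommand{\head}[1]{\par\bigskip\noindent\textbf{#1}}
\newenvironment{stmt}[1]{\par\bigskip\noindent\textbf{#1}\ \itshape}{\par\medskip}
\newcommand{\pru}{\par\medskip\noindent\textbf{Proof:}\ }
\newcommand{\ep}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title[Lattices in products of trees]{Quasi-isometric rigidity of $S$-arithmetic lattices in products of trees}
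\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry of a finitely generated, irreducible, non-cocompact $S$-arithmetic lattice over a global function field is a finite distance from a commensurator. The case that had remained open is that of lattices in products of trees, such as $\mathbf{SL_2}(\Fq[t,t^{-1}])$.
\end{abstract}

\maketitle

\sect{1. Introduction}

Schwartz, Farb--Schwartz, and Eskin proved that commensurators account for all quasi-isometries of an irreducible non-cocompact lattice in a real semisimple Lie group, unless the lattice is virtually free (\cite{S1}, \cite{FS}, \cite{S2}, \cite{Es}). Taback proved the same for $\mathbf{SL_2}(\mathbb{Z}[1/p])$ \cite{Ta}.

Wortman took up general $S$-arithmetic lattices in \cite{W2}, assuming that no factor of the ambient group has rank one. Over number fields he identified the quasi-isometry group of a non-cocompact lattice with the commensurator. Over function fields he placed it between the commensurator and the automorphism group of the ambient group. He closed that gap in an appendix to a paper of Einsiedler--Mohammadi, using their theorem on orbit closures \cite{EM}. In \cite{W3} he removed the assumption on factors over number fields, and he noted that his argument also works over function fields as long as one factor has higher rank.

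This leaves the lattices over function fields for which \emph{every} factor has rank one. They act on products of trees, and they include $\mathbf{SL_2}(\mathcal{O}_S)$ whenever $|S|\geq 2$. We settle this case.

\head{Standing notation.} Let $K$ be a global field, $S$ a finite nonempty set of places that includes the archimedean ones, and $\G$ a connected, noncommutative, absolutely almost simple $K$-group. Put $G^{\rm ad}=\prod_{v\in S}\mathbf{Ad(G)}(K_v)$. As in \cite{W2}, $\comm(\ar)$ is the group of topological automorphisms of $G^{\rm ad}$ that commensurate the image of $\ar$, and $\QI(\ar)$ is the quasi-isometry group.

\head{The quasi-isometry group.} The classification now holds with no condition on the characteristic or on the local ranks.

\begin{stmt}{Theorem 1.1}
Suppose that $\G$ is $K$-isotropic, and that $\ar$ is finitely generated and not virtually free. Then the natural map
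$$\comm(\ar)\longrightarrow\QI(\ar)$$
is an isomorphism of groups.
\end{stmt}

What we prove is the following uniform statement. Here $Y$ is the orbit of a base vertex under $\ar$ in the product of the Bruhat--Tits buildings of the groups $\G(K_v)$. With the restricted metric, $Y$ is quasi-isometric to $\ar$.

\begin{stmt}{Theorem 1.2}
Let $K$ be a function field, let $\G$ be simply connected and $K$-isotropic, and let $|S|\geq2$. Given $\kappa$ and $C$, there are a constant $D$ and finitely many $h_1,\dots,h_N\in\comm(\ar)$ such that every $(\kappa,C)$ quasi-isometry of $Y$ is within distance $D$ of $\gamma h_j$, for some $j$ and some $\gamma\in\ar$.
\end{stmt}

\head{Groups quasi-isometric to a lattice.} Theorem 1.2 has the usual algebraic consequence.

\begin{stmt}{Corollary 1.3}
Let $K$ be a function field, let $\G$ be adjoint and $K$-isotropic, and let $|S|\geq2$. If $\Lambda$ is finitely generated and $\phi:\Lambda\to\ar$ is a quasi-isometry, then on some finite index subgroup of $\Lambda$, the map $\phi$ is a finite distance from a homomorphism whose kernel is finite and whose image has finite index.
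\end{stmt}

\head{Reducible lattices.} Over function fields we can also dispense with irreducibility.

\begin{stmt}{Theorem 1.4}
Let $\Gamma=\Gamma^{(0)}\times\Gamma^{(1)}\times\dots\times\Gamma^{(k)}$. Suppose that $\Gamma^{(1)},\dots,\Gamma^{(k)}$ are as in Theorem 1.1, that $\Gamma^{(0)}$ is a finite (possibly empty) product of groups $\ar$ with $\G$ anisotropic, and that all the global fields involved are function fields. Then every quasi-isometry of $\Gamma$ is a finite distance from a product of quasi-isometries $\Gamma^{(i)}\to\Gamma^{(\pi i)}$, where $\pi$ is a permutation fixing $0$. In particular,
$$\QI(\Gamma^{(0)})\times\comm(\Gamma^{(1)})\times\dots\times\comm(\Gamma^{(k)})$$
has finite index in $\QI(\Gamma)$.
\end{stmt}

\head{Bibliographic note.} We quote two cases of Theorem 1.1. The number field case is recorded in Section 1.5 of \cite{W3}. The function field case with $|S|=1$ is in \cite{W2} together with the appendix to \cite{EM}, since finite generation then forces the local rank to be at least two. All other cases follow from Theorem 1.2. Our proof of that theorem does not use the rigidity theorems of \cite{W2}, \cite{W3}, or \cite{EM}.

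The proof starts by splitting a quasi-isometry as a product. Splittings of this kind are in Proposition 10.1 of \cite{Es} and Section 2.3 of \cite{W3}; see also Nguyen \cite{Ng} for embeddings, and Li--Yu--Zheng \cite{LYZ} for random subsets of a product of two trees. We need uniform constants and, for Theorem 1.4, reducible lattices, so we include a proof. Its use of ergodic theory and of branching flats is Eskin's \cite{Es}, as adapted to buildings in \cite{W2}. Asymptotic cones were applied to non-cocompact lattices by Dru\c{t}u \cite{Dr}. Our count of Weyl chambers is in the spirit of Fisher--Whyte \cite{FW}, and the passage from sublinear to bounded errors is modeled on Kapovich--Kleiner--Leeb \cite{KKL}.

\head{Comparison with earlier proofs.} The new ideas come after the splitting. The argument of \cite{W3} restricts a quasi-isometry to a smaller arithmetic group that is already known to be rigid. Inside $\mathbf{SL_2}(\Fq[t,t^{-1}])$ that group would be $\mathbf{SL_2}(\Fq[t])$, which is not finitely generated. The arguments of \cite{S2} and \cite{Ta} show that a pattern preserving quasi-isometry of a horosphere is affine. Here the horospheres are modeled on lamplighter groups, and Dymarz--Liu--Macura--Morris-Wright showed that the corresponding statement fails for lamplighters \cite{DLMM}.

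We prove instead that a quasi-isometry with given constants is determined, up to finite distance, by its values on a ball of fixed radius. It follows that there are only finitely many such quasi-isometries up to translation, and this forces each of them to commensurate the lattice. Neither horospheres nor orbit closure theorems are needed.

\sect{2. Definitions}

\noindent\textbf{Coarse notions.} A map $\phi$ of metric spaces is a \emph{$(\kappa,C)$ quasi-isometric embedding} if
$$\kappa^{-1}d(x,y)-C\leq d(\phi(x),\phi(y))\leq\kappa d(x,y)+C$$
for all $x,y$. It is a \emph{$(\kappa,C)$ quasi-isometry} if, in addition, every point of the target is within $C$ of the image. The self-quasi-isometries of $Z$, modulo finite distance, form the group $\QI(Z)$.

We write $B_x(r)$ and $\nd_r(Z)$ for closed balls and neighborhoods. A subset is \emph{coarsely dense} if one of its metric neighborhoods is the whole space. The \emph{displacement} of a map $\phi$ from a subset of a space into that space is $\|\phi\|=\sup_z d(\phi(z),z)$.

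\head{The general setting.} Let $S$ be a finite set with $|S|\geq2$. For $v\in S$, let $G_v$ be the group of rational points of a simply connected, absolutely almost simple, isotropic group over a nonarchimedean local field. Let $X_v$ be its building, scaled so that chambers have diameter one. Fix an apartment $\ap_v$, of dimension $n_v$, and a special vertex $o_v\in\ap_v$. Let $\KK_v$ be the stabilizer of $o_v$, and let $V_v=G_vo_v$. The set $V_v$ is coarsely dense in $X_v$ and its balls are finite.

The products over $S$ are denoted by $G$, $X$, $\ap$, $o$, $\KK$, and $V$, and a subscript $I$ denotes the product over $I\se S$. We regard $\ap$ as a Euclidean vector space of dimension $n$ with origin $o$. It is the orthogonal sum of the $\ap_v$, which are the irreducible summands for the finite Weyl group $W$. Fix a subgroup $A\cong\mathbb{Z}^n$ of $G$ that acts on $\ap$ as a lattice of translations.

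Let $\Gamma$ be any lattice in $G$. Put $Y=\Gamma o$, with the metric restricted from $X$, and let $Y_I$ be its projection to $X_I$. Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$, and let $E_0=\Gamma\backslash\Gamma\KK$, a compact open set. By the Howe--Moore theorem \cite{HM}, $A$ acts ergodically on $\Gamma\backslash G$. We use three more standard facts.

\begin{itemize}
\item[(G1)] If $w\neq v$, then $y_w$ is unbounded on each fiber of $Y\to Y_v$. Indeed, the stabilizer of $o_v$ in $\Gamma$ projects to a lattice in $G_{S-\{v\}}$.

\item[(G2)] The group $G$ is generated by root elements, and each of these fixes a half-space of $\ap$ pointwise. For each wall $H\se\ap$ through $o$ there is a root element $u_H\in\KK$ such that $\ap\cap u_H\ap$ is a half-space bounded by $H$. The union $\ap\cup u_H\ap$ is the product of $H$ with an infinite tripod.

\item[(G3)] There is $t_v\in G_v$ such that $\ap_v$ and $t_v\ap_v$ have disjoint boundaries at infinity. (Since the big Bruhat cell is open and dense, all chambers of one boundary can be made opposite to all chambers of the other.) By convexity the two apartments diverge linearly. So in an asymptotic cone based at $o_v$, they meet only at the base point.
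\end{itemize}

\head{The arithmetic setting.} This is the case where $K$, $\G$, and $S$ are as in Theorem 1.2, $G_v=\G(K_v)$, and $\Gamma=\ar$. Central isogenies change $S$-arithmetic groups only by finite kernels and finite index (\cite{Mar}, I.3.2), so simple connectivity costs nothing in our other statements. Let $\bg$ be the image of $\Gamma$ in $G^{\rm ad}$. We quote the following.

\begin{itemize}
\item[(A1)] \emph{Strong approximation} \cite{Pr}. If $\emptyset\neq I\subsetneq S$, then $\Gamma$ projects densely to $G_I$. Thus $Y_I=V_I$, and the stabilizer of $o_I$ in $\Gamma$ projects densely to $\KK_I$. This stabilizer is commensurable with $\G(\mathcal{O}_{S-I})$.

\item[(A2)] For a finite nonempty set of places $T$, the group $\G(\mathcal{O}_T)$ is finitely generated if and only if $\sum_{v\in T}\rk_{K_v}\G\geq2$ \cite{Be}. The orbit map $\Gamma\to Y$ is a quasi-isometry \cite{LMR}.

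\item[(A3)] The lattice $\Gamma$ is irreducible and not cocompact (\cite{Mar}, I.3.2). By \cite{HM}, $\mu(Eg\cap E')\to\mu(E)\mu(E')$ as $g\to\infty$ in $G$, for all measurable sets $E,E'$.

\item[(A4)] \emph{Strong rigidity} (\cite{Mar}, VII.7, and \cite{Ve}). An isomorphism between finite index subgroups of two such groups $\bg$ extends to a topological isomorphism of the ambient groups $G^{\rm ad}$.
\end{itemize}

An automorphism of $G^{\rm ad}$ induces an isometry of $X$ that permutes the factors. A commensurator moves $Y$ a finite Hausdorff distance, which gives the natural map $\comm(\Gamma)\to\QI(Y)$. This map is injective. Indeed, an element of the kernel preserves each factor by (G1), has finite displacement on each factor by (A1), and so acts trivially on $X$. We regard $\bg\leq\comm(\Gamma)\leq\QI(Y)$.

\head{Asymptotic cones.} Fix a nonprincipal ultrafilter $\omega$. An asymptotic cone $X_\omega$ of $X$ is a Euclidean building with affine Weyl group $W\ltimes\ap$, and it is the product of cones of the $X_v$. A \emph{flat} always means a flat of maximal dimension. The flats of $X_\omega$ are its apartments, and they are parameterized by \emph{charts} $\ap\to X_\omega$ that respect the product structure. A \emph{wall} of $X_\omega$ is the image under a chart of a translate of a reflection hyperplane of $W$. When discussing cones, we also call these translates walls of $\ap$. The following facts come from the theory of Euclidean buildings in Sections 3--5 of \cite{KL}.

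\begin{itemize}
\item[(B1)] Two flats meet in a finite intersection of closed half-spaces bounded by walls. On that intersection their charts differ by an element of $W\ltimes\ap$.

\item[(B2)] Suppose two half-balls in flats meet exactly in their common equatorial disc, and that this disc lies in a wall. Then their union is an isometrically embedded Euclidean ball. Indeed, at each point of the disc their directions form two distinct half-apartments with a common boundary in the spherical building of directions, and hence form an apartment.

\item[(B3)] There is $\delta_0>0$ such that, if $F\neq F'$ are flats in a cone of some $X_v$, then $F'$ contains a unit speed ray $c$ with $d(c(s),F)\geq\delta_0s$ for large $s$. Take a ray toward the barycenter of a chamber at infinity of $F'$ that is not a chamber at infinity of $F$.
\end{itemize}

\sect{3. Notes}

\noindent\textbf{Remarks on Theorem 1.1.} None of its hypotheses can be dropped. Finite generation is needed for a word metric. If $\ar$ is infinite and $\G$ is $K$-anisotropic, or if $\ar$ is infinite and virtually free, then the quasi-isometry group is uncountable. The commensurator is countable, since it contains $\mathbf{Ad(G)}(K)$ with finite index. We treat $\QI(\ar)$ as an abstract group and make no assertion about the topology put on it in \cite{W2}.

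\head{Remarks on Theorem 1.2.} The theorem does not extend to quasi-isometric embeddings, even if commensurators are replaced by arbitrary homomorphisms of finite index subgroups. See Example (B).

\sect{4. Outline}

\noindent\textbf{Splitting.} In Sections 8 and 9 we show that a quasi-isometry of $Y$ is uniformly close to a product map. These sections are independent of Sections 6 and 7. They come last because they are more technical and closer to earlier work.

\head{Local rigidity.} Write $X=X_1\times X_2$, and let $\Phi_1\times\Phi_2$ coarsely preserve $Y$. Because $\Gamma$ is not cocompact, if one of the $\Phi_i$ is near the identity, then so is the other. A compactness argument makes this local: if one factor is near the identity on a very large ball, then the other stays near the identity along the whole orbit of a finitely generated subgroup. In Section 6 we apply this once in each direction, and that reaches a coarsely dense subset of $X_1$.

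\head{Finiteness.} In Section 7 we deduce that the quasi-isometries with given constants lie in finitely many cosets of $\bg$. The results of the introduction follow.

\sect{5. Examples}

\noindent\textbf{Example (A)} Let $K=\Fq(t)$ and $S=\{0,\infty\}$. Theorem 1.2 and the usual description of the commensurator (compare Lemma 7.3 of \cite{W2}) give
$$\QI\big(\mathbf{SL_2}(\Fq[t,t^{-1}])\big)\cong\mathbf{PGL_2}(\Fq(t))\rtimes B.$$
Here $B$ is the finite group of automorphisms of $K$ that preserve $S$. It is generated by $t\mapsto t^{-1}$, the maps $t\mapsto ct$ with $c\in\Fq^\times$, and the automorphisms of $\Fq$. By Corollary 1.3 and (A4), different values of $q$ give groups that are not quasi-isometric, although the products of trees on which they act are all quasi-isometric.

\head{Example (B)} Keep $\Gamma=\mathbf{SL_2}(\Fq[t,t^{-1}])$, with $q$ odd, and let $k=\Fq(t^2)$. Choose a quaternion algebra over $k$ that ramifies at exactly two places, both inert in $K$. Its norm one group $\mathbf{H}$ is $k$-anisotropic, and it splits over $k_0$, $k_\infty$, and $K$. So $\mathbf{H}(\Fq[t^2,t^{-2}])$ acts cocompactly on a product $X'$ of two $(q+1)$-regular trees, and it has a finite index subgroup contained in $\Gamma$.

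Extension of scalars gives an equivariant homothetic embedding $X'\to X$. By cocompactness its image lies in a neighborhood of $Y$. Since $X'$ is isometric to $X$, we obtain a quasi-isometric embedding $j:X\to Y$. As $g$ ranges over $G$ modulo its center, the maps $j\circ g|_Y$ are uncountably many quasi-isometric self-embeddings of $Y$, pairwise at infinite distance. Only countably many of them can be close to homomorphisms of finite index subgroups.

\sect{6. Local rigidity of product maps}

We begin with the result that will be proved in Section 8.

\begin{stmt}{Theorem 6.1}
In the general setting, for all $\kappa$ and $C$ there is a constant $D_0$ with the following property. For every $(\kappa,C)$ quasi-isometric embedding $\phi:Y\to X$ there is a permutation $\sigma$ of $S$ such that
$$d\big(\phi(y)_{\sigma v},\phi(y')_{\sigma v}\big)\leq D_0\quad\text{whenever }y,y'\in Y\text{ and }y_v=y'_v.$$
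\end{stmt}

\begin{stmt}{Lemma 6.2}
In the general setting, suppose that each $Y_v$ is either coarsely dense in $X_v$ or a direct factor of $Y$. Let $\phi$ be a $(\kappa,C)$ quasi-isometry of $Y$. Then there are $(L,L)$ quasi-isometries $\Phi_v:Y_v\to Y_{\sigma v}$ with $d(\phi(y)_{\sigma v},\Phi_v(y_v))\leq L$ for all $y\in Y$. The constant $L$ depends only on $\kappa$, $C$, and $Y$.
\end{stmt}

\pru For $x\in Y_v$ choose a lift $y\in Y$ and put $\Phi_v(x)=\phi(y)_{\sigma v}$. Changing the lift moves this point by at most $D_0$.

The map $\Phi_v$ is coarsely Lipschitz, with uniform constants. This is clear if $Y_v$ is a direct factor. In the other case, note that $\Gamma$ is transitive on $Y_v$ and that balls in $Y_v$ are finite. So for each $r$ there is an $r'$ such that points of $Y_v$ within distance $r$ have lifts within distance $r'$. That suffices, as $Y_v$ is coarsely dense in a geodesic space.

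The same construction for a coarse inverse of $\phi$ gives a permutation $\tau$ and maps $\Psi_v$. The point $\Psi_{\sigma v}\Phi_v(y_v)$ is uniformly close to $y_{\tau\sigma v}$, so $\tau=\sigma^{-1}$ by (G1). By symmetry, $\Phi_v$ and $\Psi_{\sigma v}$ are coarse inverses with uniform constants. \ep

For the rest of this section we are in the arithmetic setting. Call $\Phi:V\to X$ an \emph{$L$-product} if $\Phi(x)_{\sigma v}=\Phi_v(x_v)$ for a permutation $\sigma$ and $(L,L)$ quasi-isometric embeddings $\Phi_v:V_v\to X_{\sigma v}$. By Lemma 6.2 and (A1), each $(\kappa,C)$ quasi-isometry of $Y$ is uniformly close on $Y$ to an $L$-product $V\to V$. We call such a product its \emph{extension}.

\head{Finite displacement is uniformly bounded.}

\begin{stmt}{Lemma 6.3}
For every $L$ there is $D(L)\geq L$ such that any $L$-product $\Phi$ with $\|\Phi|_Y\|<\infty$ satisfies $\|\Phi\|\leq D(L)$.
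\end{stmt}

\pru The permutation is trivial by (G1), and each $\|\Phi_v\|$ is finite by (A1). So if the lemma fails, there are $(L,L)$ quasi-isometric embeddings $\psi_m:V_v\to X_v$ whose displacements $s_m$ are finite and tend to infinity. Conjugating by $G_v$, we may assume that $\psi_m$ moves $o_v$ by at least $s_m/2$. Rescale by $s_m$. The limit $\psi$ is a bilipschitz embedding of a cone of $X_v$ into itself. It has $\|\psi\|\leq1$, and it moves the base point $*$.

Let $F$ be the limit of a fixed apartment of $X_v$. The retraction onto that apartment centered at one of its chambers has a limit $\rho$. This is a $1$-Lipschitz retraction onto $F$ that preserves distances from $*$. The map $\rho\psi:F\to F$ is continuous and has finite displacement, so it is onto. Hence $*\in\psi(F)$.

Apply this to $\ap_v$ and to $t_v\ap_v$. Since $\psi$ is injective, (G3) gives $\psi(*)=*$, a contradiction. \ep

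\head{One factor controls the other.} Fix $v\in S$. We use the subscript $1$ for $v$ and the subscript $2$ for $S-\{v\}$. Let
$$\Gamma_1=\Gamma\cap(G_1\times\KK_2),\qquad\Gamma_2=\Gamma\cap(\KK_1\times G_2).$$
Fix $L$ and put $D=D(L)$. Let $\mathcal{P}_L$ be the set of $L$-products $\Phi=\Phi_1\times\Phi_2:V\to V$ that have trivial permutation and satisfy $\Phi(Y)\se\nd_L(Y)$. This set is closed under pointwise limits and under conjugation by $\Gamma$.

The next lemma is where non-cocompactness enters.

\begin{stmt}{Lemma 6.4}
If $\Phi\in\mathcal{P}_L$ and one of $\|\Phi_1\|$, $\|\Phi_2\|$ is finite, then $\|\Phi\|\leq D$.
\end{stmt}

\pru The argument is symmetric, so suppose $\|\Phi_2\|<\infty$. Then there is an $r$ such that $(\Phi_1(y_1),y_2)\in\nd_r(Y)$ for all $y\in Y$. The set
$$E_r=\{\,\Gamma h\mid ho\in\nd_r(Y)\,\}\se\Gamma\backslash G$$
is compact, so its complement has positive measure. By mixing, the elements $g\in G$ with $E_0g\se E_r$ form a bounded set.

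Let $x\in V_1$. Write $x=\gamma o_1$ with $\gamma\in\Gamma$, and $\Phi_1(x)=\gamma go_1$ with $g\in G_1$. For $\lambda\in\Gamma_2$, the point $\gamma\lambda^{-1}o\in Y$ has first coordinate $x$. Hence $(\gamma go_1,\gamma\lambda^{-1}o_2)\in\nd_r(Y)$. Translating by $\lambda\gamma^{-1}$ gives
$$(\lambda go_1,o_2)\in\nd_r(Y).$$
Since $\Gamma_2$ projects densely to $\KK_1$, it follows that $\KK go\se\nd_r(Y)$. That is, $E_0g\se E_r$. Therefore $d(\Phi_1(x),x)=d(go_1,o_1)$ is bounded independently of $x$. Now apply Lemma 6.3. \ep

For $\Phi\in\mathcal{P}_L$ and $s\geq0$, let $Z_i(s)$ be the set of $x\in V_i$ such that $\Phi_i$ moves every point of $V_i\cap B_x(s)$ by at most $D$. It is essential below that $D$ does not depend on $s$.

\begin{stmt}{Lemma 6.5}
For every $s$ there is an $r(s)$ with the following property. If $\Phi\in\mathcal{P}_L$, $y\in Y$, and $\{i,j\}=\{1,2\}$, then
$$y_i\in Z_i(0)\ \text{ and }\ y_j\in Z_j(r(s))\quad\Longrightarrow\quad y_i\in Z_i(s).$$
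\end{stmt}

\pru Otherwise there are counterexamples $\Phi^m$, with fixed $i$, $j$, and $s$, and with radii tending to infinity in place of $r(s)$. After conjugating by $\Gamma$, we may assume that $y=o$ in each. The points $\Phi^m(o)$ are then bounded. As balls in $V$ are finite, a subsequence is eventually constant on every ball. Its limit $\Phi\in\mathcal{P}_L$ has $\|\Phi_j\|\leq D$, while $\Phi_i$ moves some point of $B_{o_i}(s)$ by more than $D$. This contradicts Lemma 6.4. \ep

\head{Two finitely generated subgroups.} When $X$ is a product of two trees, neither $\Gamma_1$ nor $\Gamma_2$ is finitely generated. The following subgroups will serve in their place.

\begin{stmt}{Lemma 6.6}
There are finitely generated subgroups $\Lambda_1\leq\Gamma_1$ and $\Lambda_2\leq\Gamma_2$ such that $\Lambda_2\Lambda_1o_1$ is coarsely dense in $X_1$.
\end{stmt}

\pru We first choose $\Lambda_1$ so that $\KK_1\Lambda_1o_1$ is coarsely dense. Suppose $X_1$ is a tree. The group $\Gamma_1$ projects to a lattice in the nonamenable group $G_1$, so it fixes no point or end of $X_1$. Hence it contains a hyperbolic element. Let $\Lambda_1$ be the cyclic group generated by that element. This works because $\KK_1$ is transitive on each sphere about $o_1$.

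If $X_1$ is not a tree, take $\Lambda_1=\Gamma_1$, which is finitely generated by (A2). For $g\in G_1$ outside a compact set, mixing gives $E_0g\cap E_0\neq\emptyset$. Thus $kg=\gamma k'$ for some $k,k'\in\KK$ and $\gamma\in\Gamma$. Then $\gamma\in\Gamma_1$ and $go_1\in\KK_1\gamma o_1$.

It remains to find a finitely generated $\Lambda_2\leq\Gamma_2$ that projects densely to $\KK_1$, for then $\Lambda_2\Lambda_1o_1=\KK_1\Lambda_1o_1$. The profinite group $\KK_1$ is topologically finitely generated (compare \cite{BL}). To see this, choose two places $w,w'$ of $K$ other than $v$. The group $\G(\mathcal{O}_{\{v,w,w'\}})\cap\KK_1$ is dense in $\KK_1$ by (A1), and it is finitely generated by (A2).

Let $P$ be an open normal pro-$p$ subgroup of $\KK_1$, where $p$ is the characteristic of $K$. Then $P$ is topologically finitely generated, so its Frattini subgroup $P^*$ is open (\cite{DDMS}, Chapter 1). By (A1) we can choose finitely many elements of $\Gamma_2$ that represent all cosets of $P^*$ in $\KK_1$. Let them generate $\Lambda_2$, and let $Q\leq\KK_1$ be the closure of its projection. Then $(Q\cap P)P^*=P$. The Frattini property gives $P\leq Q$, and so $Q=\KK_1$. \ep

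\head{Propagation.} We come to the main step.

\begin{stmt}{Proposition 6.7}
For every $L$ there is an $R$ such that any $\Phi\in\mathcal{P}_L$ which moves each point of $V\cap B_o(R)$ by at most $L$ has finite displacement.
\end{stmt}

\pru Fix finite symmetric generating sets $\Sigma_i$ of $\Lambda_i$. Choose $s_1$, and then $s_2\geq r(s_1)$, so that $d(\alpha o_i,o_i)\leq s_i$ for all $\alpha\in\Sigma_i$. Let $R=r(s_2)$. Since $L\leq D$, the hypothesis gives $o_1\in Z_1(R)$ and $o_2\in Z_2(0)$.

For $\lambda\in\Lambda_2$, the point $\lambda o=(o_1,\lambda o_2)$ lies in $Y$. If $\lambda o_2\in Z_2(0)$, then Lemma 6.5 gives $\lambda o_2\in Z_2(s_2)$. Consequently $\lambda\alpha o_2\in Z_2(0)$ for all $\alpha\in\Sigma_2$. By induction on word length,
$$\Lambda_2o_2\se Z_2(s_2)\se Z_2(r(s_1)).$$

Now fix $\lambda\in\Lambda_2$. For $\nu\in\Lambda_1$, the point $\lambda\nu o=(\lambda\nu o_1,\lambda o_2)$ lies in $Y$. If $\lambda\nu o_1\in Z_1(0)$, then Lemma 6.5 gives $\lambda\nu o_1\in Z_1(s_1)$. Consequently $\lambda\nu\alpha o_1\in Z_1(0)$ for all $\alpha\in\Sigma_1$. This second induction starts at $\lambda o_1=o_1$, and it shows that
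$$\Lambda_2\Lambda_1o_1\se Z_1(0).$$
By Lemma 6.6, $\|\Phi_1\|<\infty$. Lemma 6.4 finishes the proof. \ep

\sect{7. From finiteness to commensurators}

We stay in the arithmetic setting until the proof of Theorem 1.4.

\begin{stmt}{Proposition 7.1}
The $(\kappa,C)$ quasi-isometries of $Y$ represent only finitely many cosets in $\bg\backslash\QI(Y)$.
\end{stmt}

\pru It suffices to show that those fixing $o$ represent finitely many elements of $\QI(Y)$. Let $\phi,\phi'$ be two of them whose extensions $\Phi,\Phi'$ have the same permutation. Let $\Psi$ be the extension of a coarse inverse of $\phi$. By Lemma 6.2 and its proof, there is an $L$, depending only on $\kappa$, $C$, and $Y$, such that $\Psi\Phi'\in\mathcal{P}_L$ and $\|\Psi\Phi\|\leq L$.

Let $R$ be given by Proposition 6.7. If $\Phi$ and $\Phi'$ agree on $V\cap B_o(R)$, then $\Psi\Phi'$ has finite displacement, so $\phi$ and $\phi'$ are a finite distance apart. Thus the class of $\phi$ is determined by a permutation together with the restriction of $\Phi$ to $V\cap B_o(R)$. That restriction is a map between two fixed finite sets. \ep

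\head{Proof of Theorem 1.2.} Let $\phi$ be a $(\kappa,C)$ quasi-isometry of $Y$, with class $q\in\QI(Y)$. The maps $\phi\circ\gamma$ have the same constants for all $\gamma\in\bg$. By Proposition 7.1, the coset $\bg q$ has a finite orbit under right multiplication by $\bg$. Its stabilizer $\Gamma'=\bg\cap q^{-1}\bg q$ therefore has finite index in $\bg$. So does $q\Gamma'q^{-1}$, by the same argument for $q^{-1}$.

By (A4), conjugation by $q$ agrees on $\Gamma'$ with an automorphism $h$ of $G^{\rm ad}$. Then $h\in\comm(\Gamma)$, and $h^{-1}q$ centralizes $\Gamma'$ in $\QI(Y)$.

Let $\chi:Y\to Y$ represent $h^{-1}q$, and let $\chi^*$ be a coarse inverse. For $\gamma\in\Gamma'$, the quasi-isometries $\chi^*\gamma^{-1}\chi\gamma$ have uniform constants and finite displacements. By Lemmas 6.2 and 6.3 these displacements are uniformly bounded. Evaluating at $o$, we find that $d(\chi(\gamma o),\gamma o)$ is bounded on $\Gamma'$. As $\Gamma'o$ is coarsely dense in $Y$, we conclude that $q=h$.

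If $\Phi$ is the extension of $\phi$, then $h^{-1}\Phi$ is a product with the same constant as $\Phi$. So Lemma 6.3 bounds the distance from $\phi$ to $h$ in terms of $\kappa$, $C$, and $Y$. By Proposition 7.1, $h$ lies in one of finitely many cosets $\bg h_j$. \ep

Theorem 1.1 follows from Theorem 1.2, (A2), and the two cases quoted in the introduction.

\head{Proof of Corollary 1.3.} Pass to the simply connected cover and regard $\phi$ as a quasi-isometry $\Lambda\to Y$, with coarse inverse $\phi^*$. The maps $\phi\circ\lambda\circ\phi^*$, for $\lambda\in\Lambda$, have uniform constants and define a homomorphism $\rho:\Lambda\to\QI(Y)$. By Proposition 7.1, $\Lambda_0=\rho^{-1}(\bg)$ has finite index in $\Lambda$.

By Theorem 1.2, $\phi\circ\lambda\circ\phi^*$ is uniformly close to $\rho(\lambda)$. Evaluating at $\phi(1)$ shows that $d(\phi(\lambda),\rho(\lambda)o)$ is bounded on $\Lambda_0$. So the homomorphism $\rho:\Lambda_0\to\bg$ is a quasi-isometry at finite distance from $\phi$. In particular its kernel is finite and its image has finite index. \ep

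\head{Proof of Theorem 1.4.} Pass to simply connected covers and discard compact factors. Then $\Gamma$ is a lattice in a product indexed by $S=S_0\sqcup\dots\sqcup S_k$, and $Y=\prod_iY_{S_i}$. We may assume $|S|\geq2$. The set $Y_v$ is coarsely dense in $X_v$ unless $\{v\}=S_i$ for some $i\geq1$, and in that case it is a direct factor of $Y$. So Lemma 6.2 replaces a quasi-isometry of $Y$ with a product of quasi-isometries $Y_v\to Y_{\sigma v}$.

Say that $I\se S$ \emph{separates} if $Y$ is coarsely dense in $Y_I\times Y_{S-I}$. The product map preserves $Y$ up to finite Hausdorff distance, so $I$ separates if and only if $\sigma I$ does. By (A1), (A3), and the cocompactness of $\Gamma^{(0)}$, a set $I$ separates exactly when $I\cap S_i$ is $\emptyset$ or $S_i$ for each $i\geq1$. Hence $\sigma$ permutes the minimal nonempty separating sets, which are $S_1,\dots,S_k$ and the singletons in $S_0$.

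A singleton $\{v\}\se S_0$ cannot be sent to an $S_i$ with $i\geq1$, because $\QI(X_v)$ is uncountable, while $\QI(\Gamma^{(i)})$ is countable by Theorem 1.1. So $\sigma$ preserves $S_0$ and permutes the other $S_i$. This proves the first assertion, and the second follows from Theorem 1.1. \ep

\sect{8. Splitting along the factors}

In this section we prove Theorem 6.1, in the general setting. The constants $\kappa$ and $C$ are fixed, and $\phi$ and $\phi_m$ denote $(\kappa,C)$ quasi-isometric embeddings $Y\to X$. We extend them to $X$ by precomposing with a closest point projection to $Y$.

We need two tools. For $\Omega\se\ap$, let $\Omega_{(\e,\rho)}$ be the set of $x\in\Omega$ such that $B_y(\e d(x,y))$ meets $\Omega$ for every $y\in\ap-B_x(\rho)$. The first tool is Theorem 1.2 of \cite{W1}, which extends a theorem of Eskin--Farb \cite{EF} to buildings.

\begin{stmt}{Theorem 8.1 (Wortman)}
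There are $M$ and $\e_0>0$, depending on $\kappa$ and $X$, with the following property. If $\e<\e_0$ and $\psi:\Omega\to X$ is a $(\kappa,C)$ quasi-isometric embedding, then $\psi(\Omega_{(\e,\rho)})$ lies within distance $N(\kappa,C,\rho,X)$ of a union of $M$ flats.
\end{stmt}

For the second, let $X_\omega$ and $X'_\omega$ be asymptotic cones of $X$, let $Z\se X_\omega$, and let $f:Z\to X'_\omega$ be a $\kappa$-bilipschitz embedding. Call a flat $F\se Z$ \emph{tame} if $f(F)$ lies in a finite union of flats. Call it \emph{branching} if it is tame and, for each wall $H\se F$, some tame flat meets $F$ in a half-space bounded by $H$. In Section 9 we prove the following.

\begin{stmt}{Proposition 8.2}
Let $F$ be a branching flat, identified with $\ap$ by a chart. Then there is a permutation $\sigma$ of $S$ such that $f(x)_{\sigma v}=f_v(x_v)$ on $F$, where $f_v$ is a $\kappa$-bilipschitz map of $\ap_v$ onto a flat in the factor of $X'_\omega$ indexed by $\sigma v$.
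\end{stmt}

We then say that $f|_F$ \emph{splits}. Note that $\sigma$ is determined by the restriction of $f$ to any nonempty open subset of $F$.

\head{Generic flats.} For a measurable set $E\se\Gamma\backslash G$ and a point $z\in\Gamma\backslash G$, put
$$T_E(z)=\{\,ao\mid a\in A,\ za\in E\,\}\se\ap.$$
Thus $T_E(za)=a^{-1}T_E(z)$ and $gT_{E_0}(\Gamma g)\se Y$. We say that a measurable set $E'$ \emph{sees} $E$ if
$$\lim_{r\to\infty}\ \frac1r\ \sup_{z\in E'}\ \sup_{x\in\ap,\,|x|\leq r}d\big(x,T_E(z)\big)=0.$$

\begin{stmt}{Lemma 8.3}
If $\mu(E)>0$, then $E$ is seen by sets of measure arbitrarily close to $1$.
\end{stmt}

\pru Use a basis of $Ao$ as coordinates on $\ap$, and let $Q$ be a box with rational vertices. The pointwise ergodic theorem for $\mathbb{Z}^n$ (\cite{Kr}, Chapter 6) applies to averages over the dilates $rQ$ when $Q$ has a vertex at the origin. By inclusion and exclusion it applies to every $Q$. So for almost every $z$ and every $Q$, the set $T_E(z)$ meets $rQ$ for all large $r$. Covering the unit ball by small boxes, we get $\sup_{|x|\leq r}d(x,T_E(z))=o(r)$ for almost every $z$. Now apply Egorov's theorem. \ep

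Choose $E_1\se E_0$ of positive measure that sees $E_0$. Choose $E_2$ that sees $E_1$, with measure so close to $1$ that
$$E_3=\bigcap_HE_2u_H^{-1}$$
has positive measure. Here $H$ ranges over the finitely many walls of $\ap$ through $o$. Call a set \emph{good} if it sees both $E_1$ and $E_3$. There are good sets of measure arbitrarily close to $1$.

Suppose that $E$ is good, $\Gamma g_m\in E$, and $\lambda_m\to\infty$. Form the cones $X_\omega$ and $X'_\omega$ with scales $\lambda_m$ and base points $g_mo$ and $\phi_m(g_mo)$ respectively. The limit of $Y$ is a set $Y_\omega\se X_\omega$, and the $\phi_m$ induce a $\kappa$-bilipschitz embedding $\phi_\omega:Y_\omega\to X'_\omega$. The value of $\phi_\omega$ at a point of $Y_\omega$ can be computed from any sequence in $X$ that represents the point.

\begin{stmt}{Lemma 8.4}
The limit of $g_m\ap$ is contained in $Y_\omega$ and is branching for $\phi_\omega$. Hence the map
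$$f:\ap\to X'_\omega,\qquad f(x)=\lim_\omega\phi_m\big(g_m(\lambda_mx)\big),$$
splits.
\end{stmt}

\pru Fix $\e<\e_0$. Because $E_1\se E_0$ sees $E_0$, there is a $\rho$ such that $T_{E_1}(z)\se(T_{E_0}(z))_{(\e,\rho)}$ for all $z$. So by Theorem 8.1, for any $h\in G$, the set $\phi_m(hT_{E_1}(\Gamma h))$ lies within a uniform distance of $M$ flats.

Suppose that the points $\Gamma h_m$ lie in a set that sees $E_1$, and that $d(h_mo,g_mo)=O(\lambda_m)$. Then $h_m\ap$ has the same limit as $h_mT_{E_1}(\Gamma h_m)\se Y$. That limit is therefore a tame flat in $Y_\omega$. This applies in particular to $h_m=g_m$.

A wall of the limit of $g_m\ap$ has the form $x+H$, where $H$ passes through the origin. Since $E$ sees $E_3$, there are $a_m\in A$ with $\Gamma g_ma_m\in E_3$ and $\lambda_m^{-1}(a_mo)\to x$. Put $h_m=g_ma_mu_H$. Then $\Gamma h_m\in E_2$, so the limit of $h_m\ap$ is tame. By (G2) it meets the limit of $g_m\ap$ in a half-space bounded by $x+H$. \ep

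We call $f$ the \emph{limit of $(\phi_m,g_m)$ at scale $\lambda_m$}.

\head{The permutation.} We next check that the permutation depends neither on the scale nor, almost everywhere, on the flat.

\begin{stmt}{Lemma 8.5}
To each $\phi$, and each $g$ such that $\Gamma g$ lies in a good set, one can assign a permutation $\sigma(\phi,g)$ so that the following hold.

\emph{(i)} At any scale, the permutation $\sigma$ of the limit $f$ of $(\phi_m,g_m)$ equals $\sigma(\phi_m,g_m)$ for $\omega$-almost all $m$.

\emph{(ii)} The limit of the sets $\phi_m(g_m\ap_v)_{\sigma v}$ is the flat $f_v(\ap_v)$.

\emph{(iii)} For fixed $\phi$, the function $g\mapsto\sigma(\phi,g)$ is almost everywhere constant.
\end{stmt}

\pru For a permutation $\tau$, let $e_\tau(\phi,g,r)$ be the supremum of
$$r^{-1}d\big(\phi(gx)_{\tau v},\phi(gx')_{\tau v}\big)$$
over all $v\in S$ and all $x,x'\in\ap\cap B_o(r)$ with $x_v=x'_v$. Suppose the limit of $(\phi_m,g_m)$ at scale $\lambda_m$ has permutation $\sigma$. Then $\lim_\omega e_\tau(\phi_m,g_m,\lambda_m)$ is $0$ if $\tau=\sigma$, and is at least $1/\kappa$ otherwise. For the latter, choose $v\neq w$ with $\tau v=\sigma w$, and compare the origin with a unit vector in $\ap_w$.

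Arguing by contradiction, we see that each good set $E$ has a radius $r_0$ with this property: for all $\phi$, all $\Gamma g\in E$, and all $r\geq r_0$, one permutation has $e_\tau<1/(4\kappa)$ and all the others have $e_\tau>1/(2\kappa)$. Since $e_\tau(\phi,g,r)\leq2e_\tau(\phi,g,r')$ when $r\leq r'\leq2r$, the distinguished permutation is the same for all $r\geq r_0$. Call it $\sigma(\phi,g)$. This proves (i).

For (ii), we must check that points $x_m\in\ap_v$ with $\lim_\omega|x_m|/\lambda_m=\infty$ contribute nothing to the limit. Apply (i) at the scale $\max\{|x_m|,\lambda_m\}$. It shows that $\phi_m(g_mx_m)_{\sigma v}$ is at distance at least $|x_m|/(2\kappa)$ from $\phi_m(g_mo)_{\sigma v}$ for $\omega$-almost all $m$, as required.

For (iii), note that $\sigma(\phi,g)$ is defined for almost every $g$. It is measurable, because $e_\tau$ is locally constant in $g$. If $u$ is a root element, then $g$ and $gu$ agree on a half-space of $\ap$. So do the limits of the constant sequences $(\phi,g)$ and $(\phi,gu)$. Hence $\sigma(\phi,gu)=\sigma(\phi,g)$ for almost every $g$. By (G2) this holds for every $u\in G$, and Fubini's theorem gives (iii). \ep

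We write $\sigma(\phi)$ for the constant in (iii). It will be the permutation in Theorem 6.1.

\head{Parallel flats.} The next lemma passes information down from very large scales to a prescribed one.

\begin{stmt}{Lemma 8.6}
Let $E$ be good and let $\Gamma g_m,\Gamma g'_m\in E$. Suppose that $g_m$ and $g'_m$ have the same $v$-component, and that $\sigma(\phi_m,g_m)=\sigma(\phi_m,g'_m)=\sigma$ for all $m$. For $x\in\ap_v$ put
$$p_m(x)=\phi_m(g_mx)_{\sigma v},\qquad p'_m(x)=\phi_m(g'_mx)_{\sigma v}.$$
If $\Delta_m\to\infty$ and $d(p_m(o),p'_m(o))=O(\Delta_m)$, then
$$d\big(p'_m(o),p_m(\ap_v)\big)/\Delta_m\longrightarrow0.$$
\end{stmt}

\pru Put $\eta_m(x)=d(p'_m(x),p_m(\ap_v))$, and let $\delta=\delta_0/(2\kappa)$ with $\delta_0$ as in (B3). Fix $m$ for the moment. The distance between $g_mx$ and $g'_mx$ is constant on $\ap_v$, and the distances from these points to $Y$ grow sublinearly in $|x|$. So $\eta_m$ grows sublinearly, and
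$$b_m=\sup_{x\in\ap_v}\big(\eta_m(x)-\delta|x|\big)$$
is finite. Also $b_m\geq\eta_m(o)$. If the lemma fails, we may pass to a subsequence on which $b_m\geq c\Delta_m$ for some $c>0$.

Choose $x_m$ such that $s_m=\eta_m(x_m)$ is at least $\delta|x_m|+b_m/2$. Then $\Delta_m=O(s_m)$ and $|x_m|=O(s_m)$, and
$$\eta_m(x)\leq2s_m+\delta|x|\quad\text{for all }x\in\ap_v.$$
Let $f$ and $f'$ be the limits of $(\phi_m,g_m)$ and $(\phi_m,g'_m)$ at scale $s_m$. Since $\Delta_m=O(s_m)$, the flats $F=f_v(\ap_v)$ and $F'=f'_v(\ap_v)$ lie in the same cone of $X_{\sigma v}$. By Lemma 8.5(ii),
$$d(z,F)\leq2+\tfrac12\delta_0\,d\big(z,f'_v(o)\big)\quad\text{for all }z\in F'.$$
So $F'=F$ by (B3). But the limit of $p'_m(x_m)$ is a point of $F'$ at distance $1$ from $F$. \ep

\head{Proof of Theorem 6.1.} Suppose there is no constant $D_0$. Then we can find a fixed $v$, a fixed $\sigma$, maps $\phi_m$ with $\sigma(\phi_m)=\sigma$, and points $y_m,y'_m\in Y$ with equal $v$-coordinates, such that
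$$\Delta_m=d\big(\phi_m(y_m)_{\sigma v},\phi_m(y'_m)_{\sigma v}\big)\longrightarrow\infty.$$
Let $t=t_v$ be as in (G3). Choose a good set $E$ whose complement has measure less than $\mu(E_0)/4$.

Write $y_m=\gamma o$ and $y'_m=\gamma'o$ with $\gamma,\gamma'\in\Gamma$. The $v$-component $c$ of $\gamma'^{-1}\gamma$ lies in $\KK_v$. If $k\in\KK$ is Haar random, then $\Gamma k$ and $\Gamma ck$ are uniformly distributed in $E_0$. So with positive probability, all four of $\Gamma k$, $\Gamma kt$, $\Gamma ck$, and $\Gamma ckt$ lie in $E$. Choose such a $k$, and put
$$g_m=\gamma k,\qquad g'_m=\gamma'ck.$$
These elements have the same $v$-component, and they send $o$ to $y_m$ and $y'_m$. By avoiding a null set of $k$, we may assume that $\sigma(\phi_m,\cdot)$ takes the value $\sigma$ at $g_m$, $g_mt$, $g'_m$, and $g'_mt$.

Take cones at scale $\Delta_m$, and let $*$ be the limit of $y_m$. Let $z$ be the limit of $\phi_m(y'_m)_{\sigma v}$, so that $d(z,\phi_\omega(*)_{\sigma v})=1$. Let $P$ and $P'$ be the limits of $g_m\ap_v$ and $g_mt\ap_v$. They lie in $Y_\omega$, and $P\cap P'=\{*\}$ by (G3).

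The points $g_mto$ and $g'_mto$ stay a bounded distance from $y_m$ and $y'_m$. So Lemma 8.6 applies to both pairs $(g_m,g'_m)$ and $(g_mt,g'_mt)$. Together with Lemma 8.5(ii), it gives points $x\in P$ and $x'\in P'$ with
$$\phi_\omega(x)_{\sigma v}=z=\phi_\omega(x')_{\sigma v}.$$
By Lemma 8.4, the other coordinates of $\phi_\omega(x)$ and $\phi_\omega(x')$ are those of $\phi_\omega(*)$. Since $\phi_\omega$ is injective, $x=x'$, and so both equal $*$. Then $z=\phi_\omega(*)_{\sigma v}$, a contradiction. \ep

\sect{9. Images of branching flats}

It remains to prove Proposition 8.2. We keep its notation.

\head{Finite unions of flats.} Let $P=F_1\cup\dots\cup F_M$ be a union of flats in $X'_\omega$. By (B1) we can mark finitely many walls in each $F_j$ so that every $F_j\cap F_l$ is an intersection of half-spaces bounded by marked walls of $F_j$. Let $P^1$ be the union of the marked walls. Let $P^2$ be the union of the intersections of two distinct marked walls of the same flat. Both sets are closed, and $P^2$ has Hausdorff dimension at most $n-2$.

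\begin{stmt}{Lemma 9.1}
Near a point of $P-P^1$, the set $P$ coincides with a flat. A small open ball in $P$ about a point of $P-P^2$ is the union of a disc in a wall with finitely many disjoint open half-balls, each lying in a flat and bounded by that disc.
\end{stmt}

\pru Take an open ball about $y\in P-P^2$ that misses all the $F_j$ and all the marked walls that do not contain $y$. Let $B_j$ denote its nonempty intersections with the $F_j$. If the $B_j$ are all equal, as happens when $y\notin P^1$, both claims are clear.

Otherwise each $B_j$ meets exactly one marked wall of $F_j$, in a disc $\Delta_j$. Each $B_j\cap B_l$ is $B_j$, a closed half of $B_j$, or $\Delta_j$. So $\bigcap_lB_l$ is either $\Delta_j$ or a half-ball bounded by $\Delta_j$. It follows that $\Delta_j$ is independent of $j$, and that any two of the open half-balls are equal or disjoint. \ep

\begin{stmt}{Lemma 9.2}
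If $H$ is a wall of a branching flat $F$, then $f(H)$ lies in a finite union of walls.
\end{stmt}

\pru Let $F'$ be a tame flat meeting $F$ in a half-space bounded by $H$, and choose $P$ as above containing $f(F\cup F')$. Suppose $x\in H$ and $f(x)\notin P^1$. By Lemma 9.1 and invariance of domain, $f(F)$ and $f(F')$ both contain a neighborhood of $f(x)$ in $P$. Then $F$ and $F'$ agree near $x$, which is false. So $f(H)\se P^1$. \ep

\head{Maps that respect walls.} The next lemma plays the role of the ``no turns'' lemma in \cite{Es}.

\begin{stmt}{Lemma 9.3}
Let $U\se\ap$ be an open cube, in orthonormal coordinates adapted to the $\ap_v$. Let $h:U\to\ap$ be a bilipschitz embedding such that $h(H\cap U)$ lies in a finite union of walls for each wall $H$. Then there is a linear isometry $\theta$ permuting the $\ap_v$ such that $\theta^{-1}h$ is a product of maps of the factors. On each factor with $n_v\geq2$, this map is the restriction of a homothety.
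\end{stmt}

\pru Let $z\in U$. Take a small open ball $B\se h(U)$ about $h(z)$. Within $h^{-1}(B)$, the walls through $z$ are mapped into the union of the walls through $h(z)$. So if $c$ is an open Weyl chamber based at $h(z)$, then the connected set $h^{-1}(c\cap B)$ lies in a single open Weyl chamber $\tau(c)$ based at $z$.

The union of the sets $h^{-1}(c\cap B)$ is dense in $h^{-1}(B)$, so $\tau$ is onto. There are $|W|$ chambers at each point, so $\tau$ is a bijection. It follows that
$$h^{-1}(\overline c\cap B)=\overline{\tau(c)}\cap h^{-1}(B).$$
Faces are intersections of closed chambers, so the germ of $h$ at $z$ induces an automorphism of the Coxeter complex of $W$. Such an automorphism is an element of $W$ composed with a symmetry of the Coxeter diagram. It is therefore induced by a linear isometry $\theta_z$ that normalizes $W$ and permutes the $\ap_v$. For each wall $H$ through the origin, $h$ takes the germ of $z+H$ onto the germ of $h(z)+\theta_zH$.

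The intersection of a wall with $U$ is connected, so $h$ maps it onto an open subset of a single wall. The direction of the image varies continuously in a parallel family of walls, and there are only finitely many directions. So it is constant. Taking $\theta=\theta_z$ for any one $z$, we see that $\theta^{-1}h$ maps each wall into a parallel wall.

Wherever $\theta^{-1}h$ is differentiable, every root is therefore an eigenvector of the transpose of the derivative. Two nonorthogonal, nonproportional roots have the same eigenvalue, because their plane contains a third root direction. By irreducibility, the derivative is scalar on each $\ap_v$.

As $\theta^{-1}h$ is Lipschitz and its derivative is diagonal almost everywhere, its $i$th coordinate is a function $h_i(x_i)$. If $i\neq j$ index coordinates of the same $\ap_v$, then $h_i'(x_i)=h_j'(x_j)$ almost everywhere on $U$. Both sides must then be the same constant. \ep

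\head{Proof of Proposition 8.2.} Choose $P$ as above containing $f(F)$, and let $N=F\cap f^{-1}(P^2)$. This set is closed and has Hausdorff dimension at most $n-2$. So almost every line in any given direction misses $N$, and $F-N$ is connected.

Let $x\in F-N$, and describe $P$ near $f(x)$ by Lemma 9.1. The set $f(F)$ is closed, and it meets each open half-ball in an open set by invariance of domain. So it contains each of the half-balls that it meets. Being an $n$-manifold, it contains exactly two of them.

By (B1) and (B2), a neighborhood of $f(x)$ in $f(F)$ is thus the image of a ball in $\ap$ under an isometric embedding $\chi$ that agrees with a chart on each of two halves. In particular, $\chi(\cdot)_w$ depends only on the $w$-coordinate. By (B1), the preimage under $\chi$ of a wall lies in a union of at most two walls. So Lemmas 9.2 and 9.3 apply to $\chi^{-1}f$ on a small cube about $x$. They give a permutation $\sigma$ with $n_{\sigma v}=n_v$, and numbers $c_v>0$, such that on this cube:

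\begin{itemize}
\item[(a)] $f(\cdot)_{\sigma v}$ is constant along segments orthogonal to $\ap_v$;
\item[(b)] if $n_v\geq2$, then $f$ takes unit speed segments parallel to $\ap_v$ to geodesics of speed $c_v$.
\end{itemize}

Since $f$ is injective, these properties determine $\sigma$ and the $c_v$ with $n_v\geq2$. They are therefore locally constant, and hence constant, on $F-N$. Local geodesics in a CAT(0) space are geodesics, so (a) and (b) hold along all lines that miss $N$. By continuity they hold along all lines.

By (a), $f(x)_{\sigma v}=f_v(x_v)$ on $F$, and each $f_v$ is $\kappa$-bilipschitz. If $n_v\geq2$, then $f_v$ is a homothetic embedding by (b), so its image is a flat. If $n_v=1$, then $f_v$ is a bilipschitz embedding of a line in an $\mathbb{R}$-tree, so its image is a geodesic line. \ep

\end{document}
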